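# Distributed Maximal Matching in o(log n) Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized LOCAL algorithm that computes a maximal matching of any $n$-vertex graph in $O(\log n/(\log\log n)^2)$ rounds with high probability. As a function of $n$, this is the first improvement on the $O(\log n)$ bound of Israeli and Itai from 1986. Combined with known lower bounds, it shows that maximal matching is strictly easier than maximal independent set on general graphs. It also shows that the randomized complexity of maximal matching is strictly below its deterministic complexity.

## 1. Introduction

We work in the LOCAL model. The vertices of a graph $G=(V,E)$ have distinct $O(\log n)$-bit identifiers and private randomness, and they know an upper bound $n$ on $|V|$. They exchange messages of unbounded size with their neighbors in synchronous rounds. Throughout, *w.h.p.* means with probability $1-n^{-\omega(1)}$.

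### Previous results

Israeli and Itai [11] computed a maximal matching in $O(\log n)$ rounds. The same bound follows from the maximal independent set (MIS) algorithms of Luby [17] and of Alon, Babai and Itai [1]. Barenboim, Elkin, Pettie and Schneider [5] obtained $O(\log\Delta+\operatorname{poly}\log\log n)$ rounds for maximum degree $\Delta$ (see also [9]). In terms of $n$ alone, $O(\log n)$ has remained the best bound.

The best randomized lower bound is $\Omega(\min\{\log\Delta,\sqrt{\log n}\})$, due to Khoury and Schild [12], improving on Kuhn, Moscibroda and Wattenhofer [15]. We will also use two other lower bounds.

* **(LB1)** Every deterministic algorithm for maximal matching needs $\Omega(\log n/\log\log n)$ rounds (Balliu et al. [2]).
* **(LB2)** Every randomized algorithm that finds an MIS with constant probability needs $\Omega(\log n/\log\log n)$ rounds (Khoury and Schild [13]). That paper leaves the complexity of maximal matching open.

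Davies-Peck [8] recently computed $(2+\varepsilon)$-approximations of maximum matching and minimum weight vertex cover in $O(\log n/(\log\log n)^2)$ rounds, for constant $\varepsilon$. His matching need not be maximal, and its failure probability is bounded only by $\varepsilon^{-1}\exp(-\Omega(\log^{1-c}n))$, for any fixed $c>0$. He asks whether maximal matching has an $o(\log n)$-round algorithm.

### New results

**Theorem 1.** A maximal matching can be computed w.h.p. in $O(\log n/(\log\log n)^2)$ rounds.

**Theorem 2.** Fix $\eta>0$. If the vertices know an upper bound $\Delta$ on the maximum degree, then a maximal matching can be computed w.h.p. in
$$O\left(\frac{\log\Delta}{\log\log n}+\log^{3/4+\eta}n\right)$$
rounds.

In particular, $O(\log\Delta/\log\log\Delta)$ rounds suffice when $\log\Delta\ge\log^{0.76}n$. So the $\Omega(\log\Delta)$ bound of [12] does not extend to these degrees.

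Theorem 1, (LB1) and (LB2) immediately give two separations.

**Corollary 3.** On general $n$-vertex graphs, the randomized complexity of maximal matching is smaller by a factor $\Omega(\log\log n)$ than both

1. the randomized complexity of MIS, and
2. the deterministic complexity of maximal matching.

We also obtain the exact factor 2 for vertex cover. The previous bound in terms of $n$ was $O(\log n)$ [11, 14], even without weights.

**Corollary 4.** For positive integer vertex weights bounded by $n^{O(1)}$, a 2-approximate minimum weight vertex cover can be computed w.h.p. in $O(\log n/(\log\log n)^2)$ rounds.

We do not settle whether $\log^{1-\Omega(1)}n$ rounds suffice, and our algorithm uses large messages.

### Outline

Known fast algorithms [3, 8] leave an edge undecided with probability about $\exp(-\log^{1-c}n)$. When $\Delta=n^{\Omega(1)}$, this is too large for either a union bound or shattering. We overcome this as follows.

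We partition the vertices into *regions* of small radius, so that each vertex sees at most $\exp(\log^{3/4}n)$ regions. The algorithm runs in epochs. Each epoch produces a fractional matching in which no vertex puts much weight on any one region, and rounds it at random.

In every epoch a few random regions *go to sleep* for a while. By the time they wake, almost all vertices that kept a noticeable load have been matched. The few survivors therefore have the sleepers almost to themselves, and they get matched with far higher probability than rounding alone provides.

The price is that a region may sleep too often. This can have probability much larger than $1/n$. However, it happens independently for different regions, so each vertex sees only a few such regions. In the end, every undecided edge leads from one of its endpoints into a region on a short list held by that endpoint. Such an instance can be finished deterministically.

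**Credit.** The trade-off between cluster radius and number of adjacent clusters is from [8], as is the idea that vertices give adjustable quotas to clusters. Polylogarithmic multiplicative steps come from [3, 4]. Our clustering proof uses ball growing and random priorities, in the spirit of [6, 16]. The last step uses the coloring trick of Cole and Vishkin [7]. The main new ingredient is the use of sleeping regions. The proofs of Theorems 1 and 2 are self-contained apart from Chernoff bounds.

## 2. Parameters and clusterings

Fix a constant $\varepsilon\in(0,1/50]$, and assume $n$ is sufficiently large in terms of $\varepsilon$. Smaller instances are solved by brute force. Put
$$L=\ln n,\qquad K=\lceil L^{\varepsilon}\rceil,\qquad J=\lceil L^{1/4}K\rceil,$$
$$\gamma=\frac1{2K^2},\qquad \tau=K^3,\qquad \rho=\frac1{1000\tau},\qquad s=\frac{12J^2}{\rho\gamma}=24000\,J^2K^5 .$$
Here $\gamma$ will be the load threshold, $\tau$ the length of a sleep, and $\rho$ the probability of falling asleep. A vertex may put weight at most $1/s$ on one region. Write $B(v,r)$ for the ball of radius $r$ around $v$ in $G$.

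**Lemma 5.** Let $2\le a\le b\le L$ be integers, and let $\alpha=4L/\sum_{r=a}^b r^{-1}$. In $O(b)$ rounds, every vertex $v$ can choose a label $(z(v),r(v))$ with $a\le r(v)\le b$ and $z(v)\in B(v,r(v))$, so that the following holds w.h.p. For every vertex $w$ and every $r$, at most $L^2e^{\alpha/r}$ distinct labels with second coordinate $r$ occur in $B(w,1)$.

*Proof.* Let $r(v)$ be the least $r\in[a,b]$ with
$$|B(v,r+2)|\le e^{\alpha/r}\,|B(v,r-2)|.$$
Such an $r$ exists. Otherwise $\sum_{r=a}^b\big(\ln|B(v,r+2)|-\ln|B(v,r-2)|\big)>4L$, whereas this sum telescopes to at most $4L$.

Every vertex draws an independent uniform priority in $[0,1]$. Let $z(v)$ be the vertex of least priority in $B(v,r(v))$.

Fix $w$ and $r$ such that some $v\in B(w,1)$ has $r(v)=r$. This condition does not depend on the priorities. Put $B^-=B(w,r-1)$ and $B^+=B(w,r+1)$. Since $B(v,r-2)\subseteq B^-$ and $B^+\subseteq B(v,r+2)$, we have $|B^-|/|B^+|\ge e^{-\alpha/r}$.

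Every $v'\in B(w,1)$ satisfies $B^-\subseteq B(v',r)\subseteq B^+$. So if $r(v')=r$, then $z(v')$ appears in the priority order of $B^+$ no later than the first element of $B^-$. The first $\lfloor L^2e^{\alpha/r}\rfloor$ elements of this order all miss $B^-$ with probability at most $e^{1-L^2}$. A union bound over $w$ and $r$ finishes the proof. ∎

We need one partition of the vertices and one partition of the edges.

**Regions.** Apply Lemma 5 with $a=J$ and $b=2J$, so that $\sum_{r=a}^b r^{-1}\ge1/2$. A *region* is the set of all vertices with a given label $(z,r)$, and $z$ is its center. Let $A(v)$ be the region of $v$. Each region lies within distance $2J$ of its center. W.h.p., the number of regions meeting any ball $B(v,1)$ is at most
$$(J+1)L^2e^{8L/J}\le \exp(L^{3/4}/200). \tag{1}$$

**Teams.** An *$\alpha$-partition* is a partition of $E$ into *teams*. Each team $P$ has a leader vertex and an integer radius $r_P\in[1,K]$, and the following must hold:

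* every endpoint of an edge of $P$ is within distance $2r_P$ of the leader;
* for each $r$, each vertex is incident with at most $L^2e^{\alpha/r}$ teams of radius $r$.

We use two constructions.

* **(T1)** Apply Lemma 5 with $a=2$ and $b=K$. Give each edge the label $(z,r)$ of its endpoint with the smaller identifier. Edges with equal labels form a team, with leader $z$ and radius $r$. W.h.p. this is an $\alpha$-partition with $\alpha=O(L/\ln K)$.
* **(T2)** Make each edge a team of radius 1, led by one of its endpoints. This is an $\alpha$-partition with $\alpha=\ln\Delta$.

We prove the following statement.

**Proposition 6.** Given an $\alpha$-partition, with $\alpha$ known to all vertices, a maximal matching can be computed w.h.p. in $O(\alpha/\ln K+L^{3/4+11\varepsilon})$ rounds.

From now on, fix the $\alpha$-partition and a partition into regions satisfying (1). The algorithm has $T=N\tau$ epochs, where
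$$N=\left\lceil\max\left\{L^{3/4},\ \frac{160\,\alpha}{\tau K\ln K}\right\}\right\rceil .$$
Note that $JN\ge KL$, so $e^{-\Omega(JN)}=n^{-\omega(1)}$.

## 3. Fractional matchings on a changing edge set

For $x\in\mathbb R_{\ge0}^E$, a vertex $v$ and a set $S\subseteq V$, write
$$x(v,S)=\sum_{u\in S:\,uv\in E}x_{uv},\qquad x(v)=x(v,V).$$

The *resources* at $v$ are $v$ itself and the pairs $(v,A)$, where $A$ is a region containing a neighbor of $v$. Their *loads* under $x$ are
$$x[v]=x(v),\qquad x[(v,A)]=s\cdot x(v,A).$$
An edge $uv$ *uses* the four resources $u$, $v$, $(u,A(v))$ and $(v,A(u))$.

At the start of each epoch $t$, some set of edges is declared *active*. The procedure below returns a vector $x^t$ supported on the active edges. A resource $a$ is *hot* in epoch $t$ if $x^t[a]\ge\gamma$. An epoch is *cold* for an edge if the edge is active and none of its four resources is hot.

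**Lemma 7.** There is a deterministic procedure, taking $O(K)$ rounds per epoch, such that for every sequence of active sets:

1. all loads of every $x^t$ are at most 1, so that $x^t(v)\le1$, $x^t(v,A)\le1/s$ and $x^t_e\le1/s$;
2. every edge has at most $T/10$ cold epochs.

*Proof.* For each resource $a$ at $v$ and each team $P$ incident with $v$, the vertex $v$ maintains a quota $q(a,P)$. Initially
$$q(a,P)=L^{-4}e^{-\alpha/r_P}.$$
Quotas carry over from one epoch to the next.

An epoch starts with $x=0$ and consists of $K$ *ticks* of four rounds each. A team $P$ performs $\lfloor K/r_P\rfloor$ consecutive *iterations*, each lasting $r_P$ ticks.

In an iteration, the leader collects the active edges of $P$ and the current quotas $q(\cdot,P)$. It greedily computes a maximal vector $y\ge0$ on these edges subject to $y[a]\le q(a,P)$ for all $a$, and returns $y$ to the endpoints. By maximality, every active edge of $P$ uses a resource $a$ with $y[a]=q(a,P)$.

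At the end of each tick, all vectors that have just been returned are added to $x$. Then, for each such vector $y$, returned by a team $P$, and each resource $a$, we apply this rule:

> If $y[a]=q(a,P)$ and $x[a]<\gamma$, multiply $q(a,P)$ by $K$.

At the end of the epoch, we output $x^t=x$ and halve all quotas.

*Part 1.* We claim that $\sum_Pq(a,P)\le K\gamma$ at the start of every epoch. Initially this sum is at most $KL^{-2}\le K\gamma$.

An application of the rule increases the sum by $(K-1)y[a]$. Consider the last application at $a$ in an epoch. At that moment $x[a]<\gamma$, and $x$ already includes every vector $y$ that caused an application at $a$ in this epoch. So the total increase during the epoch is at most $K\gamma$. The sum therefore stays at most $2K\gamma=1/K$, and halving restores the claim.

Quotas do not decrease before the halving, and each team performs at most $K$ iterations. Hence $x^t[a]\le K\cdot(1/K)=1$.

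*Part 2.* Let $e$ belong to a team $P$ of radius $r$. Let $\Pi$ be the product of $q(a,P)$ over the four resources $a$ used by $e$. Initially $\Pi=L^{-16}e^{-4\alpha/r}$, and $\Pi\le1$ at all times. The only decrease of $\Pi$ is a division by 16 in each epoch.

In an epoch that is cold for $e$, the loads of all four resources stay below $\gamma$. So each of the $\lfloor K/r\rfloor\ge K/(2r)$ iterations multiplies $\Pi$ by at least $K$. If $e$ has $c$ cold epochs, then
$$c\cdot\frac{K}{2r}\ln K\le \frac{4\alpha}r+16\ln L+T\ln16 .$$
Since $r\le K$, this gives
$$c\le\frac{8\alpha}{K\ln K}+\frac{32\ln L+6T}{\ln K}.$$
The first term is at most $T/20$ by the choice of $N$. The second is $o(T)$. ∎

## 4. The main loop

We maintain a matching, initially empty. A vertex is *free* if it is unmatched. Each region, together with its vertices, is either *awake* or *asleep*. Initially all regions are awake.

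Each region has one independent coin per epoch, which shows heads with probability $\rho$. The center draws all these coins at the start and distributes them in $O(J)$ rounds. The coin of epoch $t$ is not used before step 2 of that epoch, so in the analysis we reveal it only then.

Put $m=\tau\gamma/40=K/80$. For $t=1,\dots,T$, epoch $t$ consists of four steps.

1. **Weights.** An edge is active if both endpoints are free and awake. Compute $x^t$ by Lemma 7.

2. **Sleep.** Every awake region whose coin for epoch $t$ shows heads falls asleep. Let $Z_t$ be the set of vertices in these regions. Let $\tilde x^t$ be $x^t$ with all edges that meet $Z_t$ set to zero.

3. **Round.** Each vertex independently becomes a sender or a receiver, with probability $1/2$ each. Each sender $u$ independently proposes to at most one neighbor, choosing $v$ with probability $\tilde x^t_{uv}$. Each receiver that gets a proposal is matched to one of its proposers.

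4. **Rescue.** If $t>\tau$, put $t'=t-\tau$ and
$$X_{t'}=\Big\{w:\ w\text{ is now free and awake, and }\sum_{i=t'}^{t'+\tau}\tilde x^i(w)\ge m\Big\}.$$
Each $u\in Z_{t'}$ with $x^{t'}(u,X_{t'})>0$ independently makes an offer to one neighbor $w\in X_{t'}$, chosen with probability $x^{t'}_{uw}/x^{t'}(u,X_{t'})$. Each vertex that gets an offer is matched to one of the vertices that made one. Then the regions in $Z_{t'}$ wake up.

The rescue uses the *old* weights $x^{t'}$, computed just before $Z_{t'}$ was chosen.

These steps maintain a matching. In step 3, proposals travel only between free, awake vertices. In step 4, a vertex $u$ that makes an offer has $x^{t'}(u)>0$, so it was free when it fell asleep. It has taken no part in any rounding or rescue since then, so it is still free. Being asleep, it does not belong to $X_{t'}$.

The loop takes $O(TK)=O(\alpha/\ln K+L^{3/4}K^4)$ rounds.

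## 5. Frequently hot vertices get matched

### 5.1 Rounding

**Lemma 8.** Condition on the history before step 3 of epoch $i$. For every fixed $U\subseteq V$, the probability that this step matches no vertex of $U$ is at most $e^{-\mu/32}$, where $\mu=\sum_{v\in U}\tilde x^i(v)$.

*Proof.* Write $x=\tilde x^i$. For a uniformly random subset $U'\subseteq U$, the expectation of $\sum_{v\in U'}x(v,V\setminus U')$ is at least $\mu/4$. Fix a subset $U'$ attaining this bound. For $v\in U'$, put $b_v=x(v,V\setminus U')\le1$.

Let $Y$ be the set of receivers in $U'$. Given $Y$, each $u\notin U'$ independently proposes to a vertex of $Y$ with probability $x(u,Y)/2$. Any such proposal causes a vertex of $U$ to be matched. The probability that there is none is at most $\exp(-\sum_{v\in Y}b_v/2)$.

Now average over $Y$, using $(1+e^{-a})/2\le e^{-a/4}$ for $a\in[0,1]$. The probability in question is at most
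$$\prod_{v\in U'}\frac{1+e^{-b_v/2}}2\le\exp\Big(-\sum_{v\in U'}\frac{b_v}8\Big)\le e^{-\mu/32}. \qquad ∎$$

Put $\delta=e^{-m/32}$. Since $m\ge L^{\varepsilon}/80$ and $s=L^{O(1)}$, we have $\delta\le J/s$.

**Lemma 9.** Let $t\le T-\tau$, and condition on the history through step 2 of epoch $t$. For every fixed $U\subseteq V$,
$$\Pr[U\subseteq X_t]\le\delta^{|U|}.$$

*Proof.* Let $\mu_i=\sum_{v\in U}\tilde x^i(v)$. Let $I_i$ be the indicator that step 3 of epoch $i$ matches no vertex of $U$. The value $\mu_i$ is determined before that step. By Lemma 8, the conditional expectation of $I_ie^{\mu_i/32}$ given the history before that step is at most 1. Hence
$$\mathbb E\prod_{i=t}^{t+\tau}I_ie^{\mu_i/32}\le1 .$$
If $U\subseteq X_t$, then all these $I_i$ equal 1 and $\sum_i\mu_i\ge m|U|$. The product is then at least $\delta^{-|U|}$, and Markov's inequality applies. ∎

### 5.2 Rescue

For a vertex $v$ and $t\le T-\tau$, let $\mathcal E(v,t)$ be the event that all of the following hold:

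* $v$ is hot in epoch $t$;
* $v$ is hot in at least $\tau/20$ of the epochs $t,\dots,t+\tau$;
* $v$ is awake throughout these epochs;
* $v$ is free at the end of epoch $t+\tau$.

The next lemma is the key estimate. Its exponent $J$ is much larger than the number of rounds in the window, which is $O(K^4)$.

**Lemma 10.** Conditioned on any history before epoch $t$, we have $\Pr[\mathcal E(v,t)]\le3e^{-J}$.

*Proof.* Let $R=x^t(v,Z_t)$ be the weight of $v$ on the new sleepers. For $u\in Z_t$, let $h(u)=x^t(u,X_t)$, which measures the competition for $u$ in the rescue. When $R>0$, let
$$H=\sum_{u\in Z_t}\frac{x^t_{uv}}R\,h(u),$$
where non-edges have weight zero. Consider three events.

* $\mathcal B_1$: in some epoch $i\in[t,t+\tau]$, the vertex $v$ is hot and $x^i(v,Z_i)\notin[\rho x^i(v)/2,\ 2\rho x^i(v)]$.
* $\mathcal B_2$: $R>0$ and $H\ge6J/s$.
* $\mathcal B_3$: $v\in X_t$, $R\ge\rho\gamma/2$ and $H<6J/s$, but $v$ gets no offer in epoch $t+\tau$.

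Suppose $\mathcal E(v,t)$ occurs and $\mathcal B_1$ does not. Then $R\ge\rho\gamma/2$. In every epoch $i$ of the window in which $v$ is hot, we have $v\notin Z_i$, and so
$$\tilde x^i(v)=x^i(v)-x^i(v,Z_i)\ge\gamma/2.$$
These values sum to at least $(\tau/20)(\gamma/2)=m$, so $v\in X_t$. Since $v$ stays free, it gets no offer. Thus
$$\mathcal E(v,t)\subseteq\mathcal B_1\cup\mathcal B_2\cup\mathcal B_3.$$
We show that each of the three events has probability at most $e^{-J}$.

*The event $\mathcal B_1$.* Condition on the history through step 1 of epoch $i$, and suppose $v$ is hot. Every region $A$ with $x^i(v,A)>0$ is awake, and these regions fall asleep independently with probability $\rho$. So $x^i(v,Z_i)$ is a sum of independent variables in $[0,1/s]$, with mean $\rho x^i(v)\ge\rho\gamma$. By Chernoff bounds, it leaves the stated interval with probability at most
$$2e^{-s\rho\gamma/8}=2e^{-3J^2/2}.$$
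Summing over the $\tau+1$ epochs gives $\Pr[\mathcal B_1]\le e^{-J}$.

*The event $\mathcal B_2$.* Condition on the history through step 2 of epoch $t$, which fixes $x^t$, $Z_t$ and $R$. By Lemma 9, for each $u\in Z_t$,
$$\mathbb E\,h(u)^J\le\sum_{w_1,\dots,w_J}x^t_{uw_1}\cdots x^t_{uw_J}\,\delta^{|\{w_1,\dots,w_J\}|}\le(\delta+J/s)^J\le(2J/s)^J .$$
For the middle inequality, sum over $w_J,w_{J-1},\dots,w_1$ in this order. The choices of $w_i$ outside $\{w_1,\dots,w_{i-1}\}$ contribute a factor of at most $\delta x^t(u)\le\delta$. The choices inside this set contribute at most $J/s$, since each edge has weight at most $1/s$.

Since $H$ is a fixed convex combination of the $h(u)$, convexity gives $\mathbb E H^J\le(2J/s)^J$. By Markov's inequality, $\Pr[\mathcal B_2]\le3^{-J}$.

*The event $\mathcal B_3$.* Condition on the history just before the offers of epoch $t+\tau$. Suppose $v\in X_t$, $R\ge\rho\gamma/2$ and $H<6J/s$. Each $u\in Z_t$ with $x^t_{uv}>0$ independently makes its offer to $v$ with probability $x^t_{uv}/h(u)$. By Jensen's inequality, the sum of these probabilities satisfies
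$$\sum_u\frac{x^t_{uv}}{h(u)}\ge\frac RH\ge\frac{\rho\gamma s}{12J}=J .$$
So $v$ gets no offer with probability at most $e^{-J}$. ∎

### 5.3 Many windows

Call a region *lazy* if at least $N/100$ of its $T$ coins show heads.

**Lemma 11.** W.h.p., every vertex that is free after epoch $T$ and whose region is not lazy is hot in fewer than $T/10$ epochs.

*Proof.* Fix $v$. Split the epochs into $N$ consecutive blocks of length $\tau$. For $b<N$, let $\mathcal F_b$ be the union of the events $\mathcal E(v,t)$ over all $t$ in block $b$.

The event $\mathcal F_b$ is determined by the end of block $b+1$. By Lemma 10, its probability given any history before block $b$ is at most $3\tau e^{-J}\le e^{-J/2}$. Hence, for any fixed set $I\subseteq\{1,\dots,N-1\}$ of indices of equal parity,
$$\Pr\Big[\bigcap_{b\in I}\mathcal F_b\Big]\le e^{-J|I|/2}. \tag{2}$$

Suppose $v$ violates the lemma. Since $v$ is hot in at least $N\tau/10$ epochs, at least $N/20$ blocks contain at least $\tau/20$ epochs in which $v$ is hot. From these blocks, discard block $N$. Also, for every head of $A(v)$, say in block $b'$, discard blocks $b'-1$, $b'$ and $b'+1$. The number of blocks that remain is at least
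$$\frac N{20}-\frac{3N}{100}-1\ge \frac N{100}.$$

A head in block $b'$ can cause sleep only during blocks $b'$ and $b'+1$. So if block $b$ remains, then $v$ is awake throughout blocks $b$ and $b+1$. Thus $\mathcal E(v,t)$ occurs for the first epoch $t$ of block $b$ in which $v$ is hot.

It follows that $\mathcal F_b$ occurs for at least $N/200$ indices of equal parity. By (2), this has probability at most $2^Ne^{-JN/400}=n^{-\omega(1)}$. A union bound over $v$ finishes the proof. ∎

## 6. The remaining edges

After epoch $T$, each vertex $v$ forms a list $\Lambda(v)$. The list consists of those regions $A$ that contain a neighbor of $v$ and satisfy at least one of two conditions:

* $A$ is lazy;
* the resource $(v,A)$ was hot in at least $T/10$ epochs.

This takes one round. Put $k=J+10s/\gamma=O(J^2K^7)$.

**Lemma 12.** W.h.p., both of the following hold.

1. Every list has at most $k$ entries.
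2. Every edge $uv$ with two free endpoints satisfies $A(v)\in\Lambda(u)$ or $A(u)\in\Lambda(v)$.

*Proof.* *Part 1.* Let $g=\lceil N/100\rceil$. Since $T\rho=N/1000$, a region is lazy with probability at most
$$\binom Tg\rho^g\le\Big(\frac{eT\rho}g\Big)^g\le(e/10)^g\le e^{-N/100}.$$
These events are independent for different regions. By (1), at most $e^{N/200}$ regions meet $B(v,1)$. The probability that at least $J$ of them are lazy is at most
$$\big(e^{N/200}e^{-N/100}\big)^J=e^{-JN/200}=n^{-\omega(1)}.$$
So w.h.p. every list contains fewer than $J$ lazy regions.

If $(v,A)$ is hot in epoch $t$, then $x^t(v,A)\ge\gamma/s$. Since $x^t(v)\le1$, at most $s/\gamma$ pairs at $v$ are hot in any one epoch. Hence at most $10s/\gamma$ of them are hot in at least $T/10$ epochs.

*Part 2.* Assume the conclusion of Lemma 11. Suppose that $u$ and $v$ are adjacent and free, and that $A(v)\notin\Lambda(u)$ and $A(u)\notin\Lambda(v)$. Then neither region is lazy. Every epoch is of at least one of the following kinds.

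* The edge $uv$ is inactive. Then one of the two regions is asleep at the start of the epoch. There are at most $2\tau N/100=T/50$ such epochs.
* The epoch is cold for $uv$. There are at most $T/10$ such epochs, by Lemma 7.
* The vertex $u$ or the vertex $v$ is hot. There are fewer than $2T/10$ such epochs, by Lemma 11.
* The pair $(u,A(v))$ or the pair $(v,A(u))$ is hot. There are fewer than $2T/10$ such epochs, by the definition of the lists.

These counts add up to less than $T$, a contradiction. ∎

**Lemma 13.** Given lists as in Lemma 12, the matching can be extended to a maximal matching deterministically in $O(Jk\log\log n)$ rounds.

*Proof.* First, each region center extends the matching maximally among the edges inside its region. This takes $O(J)$ rounds. Each vertex then deletes its own region from its list.

We now run phases $i=1,\dots,k$. In phase $i$, let $p(u)$ be the $i$-th entry of $\Lambda(u)$, if there is one. The phase will ensure that every edge $uv$ with $A(v)=p(u)$ has a matched endpoint. By Lemma 12, the matching is then maximal after the last phase.

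View region labels as bit strings of a common length $O(\log n)$. If $p(u)$ exists, give $u$ the color $(j,\beta)$. Here $j$ is the first position at which the labels of $A(u)$ and $p(u)$ differ, and $\beta$ is bit $j$ of the label of $A(u)$. All other vertices get one extra color.

If $A(v)=p(u)$, then $u$ and $v$ have different colors. Indeed, a common color $(j,\beta)$ would mean that the labels of $A(u)$ and $A(v)=p(u)$ agree at position $j$.

Encode the colors with $O(\log\log n)$ bits. For each bit position $\ell$ and each value $\sigma\in\{0,1\}$ in turn, do the following.

1. Let $S$ be the set of free vertices whose color has value $\sigma$ at position $\ell$.
2. The center of each region $A$ computes a maximal matching between $\{u\in S:p(u)=A\}$ and the free vertices of $A\setminus S$.
3. All these matchings are added to the current matching.

The vertex sets handled by different regions are disjoint, so the result is a matching. The set handled by $A$ lies within distance $2J+1$ of its center, so each choice of $(\ell,\sigma)$ takes $O(J)$ rounds.

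Let $uv$ be an edge with $A(v)=p(u)$. For some $(\ell,\sigma)$, the color of $u$ has value $\sigma$ at position $\ell$ and the color of $v$ does not. After that step, $u$ or $v$ is matched. ∎

## 7. Proofs of the main results

**Proof of Proposition 6.** Compute the regions, run the main loop, and apply Lemma 13. By Lemmas 5 and 12, the result is a maximal matching w.h.p. The number of rounds is
$$O(J)+O\Big(\frac{\alpha}{\ln K}+L^{3/4}K^4\Big)+O(J^3K^7\log L)=O\Big(\frac\alpha{\ln K}+L^{3/4+11\varepsilon}\Big). \qquad ∎$$

**Proof of Theorem 1.** Take $\varepsilon=1/50$ and use the teams (T1), which are computed in $O(K)$ rounds. Then $\ln K=\Theta(\log\log n)$ and $\alpha=O(\log n/\log\log n)$. Proposition 6 gives
$$O\Big(\frac{\log n}{(\log\log n)^2}+\log^{0.97}n\Big)=O\Big(\frac{\log n}{(\log\log n)^2}\Big)$$
rounds. ∎

**Proof of Theorem 2.** Take $\varepsilon=\min\{1/50,\eta/11\}$, and apply Proposition 6 with the teams (T2). ∎

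**Proof of Corollary 4.** We use the reduction of [10]. Replace each vertex $v$ by $w(v)$ copies, where $w(v)$ is its weight. Replace each edge by a complete bipartite graph between the copies of its endpoints. The new graph has $n^{O(1)}$ vertices, and $G$ can simulate it without overhead.

Compute a maximal matching $M$ of the new graph by Theorem 1. Let $C$ be the set of vertices all of whose copies are matched. By maximality, $C$ is a vertex cover of $G$, and $w(C)\le2|M|$. The copies of any vertex cover of $G$ cover all edges of $M$, so $|M|$ is at most the optimum weight. ∎

## References

1. N. Alon, L. Babai, A. Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. *J. Algorithms*, 1986.
2. A. Balliu, S. Brandt, J. Hirvonen, D. Olivetti, M. Rabie, J. Suomela. Lower bounds for maximal matchings and maximal independent sets. *J. ACM*, 2021.
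3. R. Bar-Yehuda, K. Censor-Hillel, M. Ghaffari, G. Schwartzman. Distributed approximation of maximum independent set and maximum matching. *PODC*, 2017.
4. R. Bar-Yehuda, K. Censor-Hillel, G. Schwartzman. A distributed $(2+\varepsilon)$-approximation for vertex cover in $O(\log\Delta/\varepsilon\log\log\Delta)$ rounds. *J. ACM*, 2017.
5. L. Barenboim, M. Elkin, S. Pettie, J. Schneider. The locality of distributed symmetry breaking. *J. ACM*, 2016.
6. G. Călinescu, H. Karloff, Y. Rabani. Approximation algorithms for the 0-extension problem. *SODA*, 2001.
7. R. Cole, U. Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. *Information and Control*, 1986.
8. P. Davies-Peck. Distributed approximate maximum matching and minimum vertex cover via generalized graph decomposition. arXiv:2605.13264, 2026.
9. M. Ghaffari, M. M. Halldórsson, Y. Maus, A. Nolin. Robust shattering arguments. arXiv:2606.27847, 2026.
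10. F. Grandoni, J. Könemann, A. Panconesi. Distributed weighted vertex cover via maximal matchings. *ACM Trans. Algorithms*, 2008.
11. A. Israeli, A. Itai. A fast and simple randomized parallel algorithm for maximal matching. *Information Processing Letters*, 1986.
12. S. Khoury, A. Schild. Round elimination via self-reduction: closing gaps for distributed maximal matching. arXiv:2505.15654, 2025.
13. S. Khoury, A. Schild. No truly sublogarithmic-round algorithm for distributed MIS in the LOCAL model. arXiv:2610.18215, 2026.
14. C. Koufogiannakis, N. E. Young. Distributed algorithms for covering, packing and maximum weighted matching. *Distributed Computing*, 2011.
15. F. Kuhn, T. Moscibroda, R. Wattenhofer. Local computation: lower and upper bounds. *J. ACM*, 2016.
16. N. Linial, M. Saks. Low diameter graph decompositions. *Combinatorica*, 1993.
17. M. Luby. A simple parallel algorithm for the maximal independent set problem. *SIAM J. Comput.*, 1986.
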